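\documentclass[12pt,reqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lip}{Lip}

\title{Optimal error bounds in the invariance principle via stochastic localization for weakly dependent sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
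\maketitle

\begin{abstract}
We use stochastic localization to couple the whole trajectory of dependent partial sums $S_n=X_1+\ldots+X_n$ with a Brownian motion $B$. We then obtain the Koml\'os--Major--Tusn\'ady rate for $\psi$-mixing sequences and for chaotic dynamical systems. For uniformly bounded sequences with $\sum_r r\psi(r)<\infty$ we prove that $S_n=B(V_n)+O(\log V_n)$, where $V_n=\Var(S_n)\to\infty$, with an exponential tail for the error. Neither stationarity nor a growth rate for $V_n$ is assumed. This gives the rate $V_N^{-1/2}\log V_N$ in the weak invariance principle in every Wasserstein metric, which cannot be improved. The logarithmic almost sure rate also holds for H\"older observables of Axiom A diffeomorphisms, of sequences of full branch expanding maps, and of systems modelled by Young towers with exponential tails, such as Sinai billiard maps.
\end{abstract}

\section{Introduction}

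Let $X_1,X_2,\ldots$ be centered square integrable random variables, and put $S_n=X_1+\ldots+X_n$ and $V_n=\Var(S_n)$. The central limit theorem (CLT) compares one sum $S_N$ with a normal variable. The invariance principle compares the trajectory $(S_n)_{n\le N}$ with $(B(V_n))_{n\le N}$, where $B$ is a standard Brownian motion. In both cases the error can be measured by the best coupling. For laws $\mu,\nu$ on a normed space this leads to the Wasserstein distance
$$
\cW_p(\mu,\nu)=\inf\big\{(E\|U-U'\|^p)^{1/p}:\ U\sim\mu,\ U'\sim\nu\big\}.
$$
For trajectories we always use the maximum norm.

For iid summands with an exponential moment, Koml\'os, Major and Tusn\'ady (KMT) \cite{KMT} constructed a coupling with $S_n=B(V_n)+O(\log n)$. No better rate is possible unless the summands are Gaussian. The theorem was extended to non-identically distributed variables by Sakhanenko \cite{Sa} and to vectors by Zaitsev \cite{Za}. Chatterjee \cite{Ch} gave a proof for the simple random walk by Stein's method.

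Under weak dependence, optimal rates for a single sum are known in many cases, see \cite{Rio,DH,Ji}. Recently Hafouta and Lepp\"anen \cite{HL} obtained the optimal CLT rate $O(V_N^{-1/2})$ in $\cW_2$ for uniformly bounded $\psi$-mixing sequences with $\sum_r r^2\psi(r)<\infty$, with no stationarity and no growth rate for $V_N$. Much less is known about trajectories. Blocking and martingale methods stop at errors of order about $V_n^{1/4}$, see \cite{PS,Go,Ha}. Berkes, Liu and Wu \cite{BLW} reached $o(n^{1/p})$ for functions of iid sequences. Merlev\`ede and Rio \cite{MR} proved the rate $O(\log n)$ for bounded functions of stationary geometrically ergodic Markov chains, by reduction to the independent case through regeneration.

In this paper we prove the KMT theorem under mixing conditions alone. In the setting of \cite{HL}, and already when $\sum_r r\psi(r)<\infty$, we construct a Brownian motion such that
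$$
P\Big(\sup_{n\ge1}\big(|S_n-B(V_n)|-C\log(2+V_n)\big)>x\Big)\le Ce^{-x/C},\qquad x\ge0
$$
(Theorem \ref{thm:main}). Thus, at the price of one unavoidable logarithm, the rate of \cite{HL} holds for the entire trajectory and in every $\cW_p$. For stationary sequences we allow vector valued summands with an exponential moment (Theorem \ref{thm:stat}). To our knowledge the KMT rate was not previously known for any class defined only by a mixing condition. Our argument conditions on the past and the future at once, and it does not cover $\phi$-mixing sequences.

Strong approximation has a long history for chaotic dynamical systems, see \cite{PS,MN,Go}. Korepanov \cite{Ko} obtained the error $o(n^\delta)$, for every $\delta>0$, for Young towers with exponential tails. Cuny, Dedecker, Korepanov and Merlev\`ede \cite{CDKM} improved it to $O((\log n)^2)$. We know of no better published bound even for general H\"older observables of the doubling map. For sequences of expanding maps the known error is $O(V_n^{1/4+\delta})$ \cite{DH}. Wasserstein rates in the weak invariance principle for sequential systems are studied in \cite{LW,FW}, and further references are in \cite[Section 1]{HL}. We obtain the optimal almost sure rate $O(\log n)$ for Young towers with exponential tails, and $O(\log V_n)$ for sequences of full branch expanding maps.

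The coupling is produced by observing the partial sums in Gaussian noise and running a linear filter on the innovations. This is Eldan's stochastic localization \cite{El}, in the filtering form of \cite{EM}. Its use for CLT couplings is due to Eldan, Mikulincer and Zhai \cite{EMZ}. Our main new ingredient is the schedule of observations: at time $u$, a future sum $S_i$ is seen with noise of standard deviation proportional to $i-u$. These observations are strong enough to prevent errors from accumulating. They are also weak enough that each summand feels only a small exponential tilt, which we handle by a Stein type expansion in the spirit of the cavity method. No quantile transforms or local limit theorems are needed.

The paper is organized as follows. In Section \ref{Sec2} we prove a general coupling bound under conditions on conditional means and covariances. In Section \ref{Sec3} we apply it to functions of $\psi$-mixing processes. Section \ref{Sec4} is devoted to dynamical systems.

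\section{A general coupling bound for partial sums}\label{Sec2}

Let $X_1,X_2,\ldots$ be centered $\bR^m$-valued random variables on $(\Omega,\cA,P)$. We write $\|\cdot\|_p$ for the $L^p$ norm. Brownian motions are always constructed on an extension of the given space.

\medskip
\noindent\textbf{Assumption 1.} There are a constant $K\ge1$, numbers $\delta_j\ge0$ with $\sum_{j\ge1}4^j\delta_j\le K$, numbers $d_n\in[1/K,K]$, matrices $\Sigma_n$ with $|\Sigma_n-d_nI|\le K/n$, and $\sigma$-algebras $\cO_{n,1}\supset\cO_{n,2}\supset\cdots$ with the following properties. For all $n,j\ge1$, write
$$
r=2^j,\quad \cO=\cO_{n,j},\quad \Delta_i=X_i-E[X_i|\cO],\quad L=\sum_{i\ge1}\big(1+|i-n|/r\big)^2|\Delta_i|.
$$
Then, almost surely:
\begin{itemize}
\item[(A1)] $E[e^{L/K}|\cO]\le e^r$;
\item[(A2)] $|E[X_n|\cO]|\le\delta_j$;
\item[(A3)] $\big|\sum_{i\ge1}\Cov(X_n,X_i|\cO)-\Sigma_n\big|\le r\delta_j$.
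\end{itemize}
In addition, for all intervals $J$ of positive integers and all $p\ge1$,
\begin{itemize}
\item[(A4)] $\big\|\sum_{i\in J}|X_i|\big\|_p\le K(|J|+p)$.
\end{itemize}
One should think of $\cO_{n,j}$ as the information outside a window of radius about $2^j$ around $n$.

\begin{proposition}\label{prop:general}
Under Assumption 1 there is a standard Brownian motion $B$ in $\bR^m$ such that, with $v_k=d_1+\ldots+d_k$,
\begin{equation}\label{eq:general}
\|S_k-B(v_k)\|_p\le C(p+\log k)\qquad\text{for all }k\ge1,\ p\ge1.
\end{equation}
The constant $C$ depends only on $K$ and $m$.
\end{proposition}

\begin{remark}\label{rem:tail}
If $\|U_k\|_p\le C(p+\log k)$ for all $k,p\ge1$, then Markov's inequality with $p=1+x+2\log k$ and a union bound give
$$
P\big(|U_k|>3eC(1+x+\log k)\text{ for some }k\big)\le e^{-x},\qquad x\ge0.
$$
\end{remark}

\subsection{Proof of Proposition \ref{prop:general}}

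In this section $C,c>0$ denote constants depending only on $K$ and $m$. It is enough to construct, for each $N$, independent vectors $Z_n\sim N(0,d_nI)$ such that \eqref{eq:general} holds for $k\le N$ with $Z_1+\ldots+Z_k$ in place of $B(v_k)$. Indeed, the joint laws of the sequences $(X_n)$ and $(Z_n)$ have fixed marginals, so they are tight. A weak limit satisfies the bound for all $k$ and $p$, and $B$ is obtained by filling in Brownian bridges.

Fix $N$ and write $X=(X_1,\ldots,X_N)$. Matrices of size $N\times N$ act on the index $n$, and in the same way on each of the $m$ coordinates. Let $D=\mathrm{diag}(d_1,\ldots,d_N)$ and $e_k=(\one_{n\le k})_{n\le N}$, so that $e_k^\top X=S_k$. For $u,x\in\bR$ and $1\le i\le N$ put
$$
\ell_u(x)=1+(x-u)_+,\qquad t_i(u)=\Lambda\,\ell_u(i)^{-2}.
$$
The constant $\Lambda=\Lambda(K)$ is chosen in Lemma \ref{lem:green}. Let $W_1,\ldots,W_N$ be independent standard Brownian motions in $\bR^m$, independent of $\cA$, and define
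$$
Q_u=\sum_{i=1}^Nt_i(u)e_ie_i^\top,\qquad \zeta_u=\sum_{i=1}^Ne_iW_i(t_i(u)),\qquad Y_u=Q_uX+\zeta_u.
$$
The Gaussian process $\zeta_u$ has independent increments and covariance $Q_u$, and $Q_{-\infty}=0$. Let $\cG_u=\sigma(Y_{u'}:u'\le u)$ and $\hat E_u=E[\,\cdot\,|\cG_u]$. The $\sigma$-algebra $\cG_u$ is generated by the paths $tS_i+W_i(t)$, $t\le t_i(u)$. By the Cameron--Martin formula, the conditional law on $\cA$ given $\cG_u$ has density proportional to
\begin{equation}\label{eq:bayes}
\exp\big(\langle Y_u,X\rangle-\tfrac12\langle X,Q_uX\rangle\big).
\end{equation}
Finally, set
$$
\Gamma_u=(D^{-1}+Q_u)^{-1},\qquad \chi_{k,u}=D^{-1}\Gamma_ue_k,\qquad R_u=\hat E_u[X-D\zeta_u].
$$
A dot denotes the derivative in $u$. We omit $u$ when it is fixed.

\begin{lemma}\label{lem:identity}
There are independent $Z_n\sim N(0,d_nI)$, $n\le N$, such that for all $k\le N$ and $u_*\le N$,
\begin{equation}\label{eq:identity}
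S_k-\sum_{n\le k}Z_n=\chi_{k,u_*}^\top X-G-G'-\int_{-\infty}^{u_*}\dot\chi_{k,u}^\top R_u\,du.
\end{equation}
Here $G,G'$ are centered Gaussian vectors whose coordinates have variance at most $e_k^\top\Gamma_{u_*}e_k$.
\end{lemma}

\begin{proof}
The innovation $\xi_u=Y_u-\int_{-\infty}^u\dot Q_s\hat E_sX\,ds$ is a continuous $(\cG_u)$-martingale with deterministic bracket $Q_u$. By L\'evy's theorem it is Gaussian with independent increments. Take $Z'\sim N(0,\Gamma_N)$ independent of everything else, and put $Z=\int_{-\infty}^N\Gamma_u\,d\xi_u+Z'$. Since $\dot\Gamma=-\Gamma\dot Q\Gamma$ and $\Gamma_{-\infty}=D$, we have $Z\sim N(0,D)$ and $Z-\int_{-\infty}^{u_*}\Gamma\,d\xi\sim N(0,\Gamma_{u_*})$.

Next, $\Gamma^{-1}\hat EX-Y=D^{-1}R$, and therefore
$$
d(\Gamma Y)=\Gamma\,d\xi+\Gamma\dot Q\Gamma(\Gamma^{-1}\hat EX-Y)\,du=\Gamma\,d\xi-\dot\Gamma D^{-1}R\,du.
$$
Also $X-\Gamma Y=\Gamma D^{-1}X-\Gamma\zeta$, and $\Gamma\zeta$ has covariance $\Gamma Q\Gamma\le\Gamma$. Integrating up to $u_*$ and applying $e_k^\top$ gives \eqref{eq:identity}.
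\end{proof}

The coefficients $\chi_k(n)$ decay exponentially in the distance
$$
\rho_u(x,y)=\Big|\int_x^y\frac{dz}{\ell_u(z)}\Big|.
$$
Since $\ell$ is nondecreasing, $1$-Lipschitz and at least $1$, we have
\begin{equation}\label{eq:rho}
e^{-\rho(x,y)}\le\frac{\ell(x)}{\ell(y)}\le e^{\rho(x,y)},\qquad \sum_i\frac{e^{-\rho(i,k)/2}}{\ell(i)}\le C.
\end{equation}
The second bound follows by comparison with an integral. Put
$$
\mu_k(u)=\ell_u(k)^{-1}\min\{1,k/\ell_u(k)\}^{1/2}.
$$

\begin{lemma}\label{lem:green}
If $\Lambda$ is large enough in terms of $K$, then for all $u$ and all $k,n\le N$,
$$
e_k^\top\Gamma e_k\le C\ell(k),\qquad |\chi_k(n)|\le Ce^{-4\rho(n,k)},\qquad |\dot\chi_k(n)|\le C\mu_k(u)e^{-3\rho(n,k)}.
$$
\end{lemma}

\begin{proof}
We use a weighted energy estimate of Agmon type. Let $g_k(n)=e_n^\top\Gamma e_k$ and $g_k(0)=0$, and write $\nabla f(n)=f(n)-f(n-1)$. Then $\chi_k(n)=\nabla g_k(n)/d_n$, and the equation $(D^{-1}+Q)\Gamma e_k=e_k$ reads
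\begin{equation}\label{eq:flux}
\chi_k(n)+\sum_{i=n}^Nt_ig_k(i)=\one_{n\le k}.
\end{equation}
Put $a_n=e^{5\rho(n,k)}$ and $f(n)=a_ng_k(n)$. Multiply \eqref{eq:flux} by $\nabla(a^2g_k)(n)$ and sum over $n$. This gives
$$
\sum_n\frac1{d_n}\Big[(\nabla f(n))^2-\Big(\frac{a_n}{a_{n-1}}+\frac{a_{n-1}}{a_n}-2\Big)f(n)f(n-1)\Big]+\sum_nt_nf(n)^2=f(k).
$$
The expression in the round brackets lies between $0$ and $C/(\ell(n)\ell(n-1))$, with $C$ absolute. Hence for large $\Lambda$,
$$
\cE:=\sum_n(\nabla f(n))^2+\sum_n f(n)^2/\ell(n)^2\le Kf(k).
$$
Since $\ell$ is nondecreasing, $f(n)^2\le\sum_{i\le n}|\nabla f(i)|(|f(i)|+|f(i-1)|)\le\ell(n)\cE$. Also $f(k)^2\le k\cE$. It follows that $\cE\le K^2\min\{\ell(k),k\}$, and so
\begin{equation}\label{eq:g}
|g_k(n)|\le K\sqrt{\ell(n)\min\{\ell(k),k\}}\;e^{-5\rho(n,k)}.
\end{equation}
This contains the first claim.

Let $b=\lceil\ell(n)\rceil$. By \eqref{eq:flux}, for $n\le n'\le\min\{n+b,N+1\}$,
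$$
\chi_k(n)=\chi_k(n')+\one_{n\le k<n'}-\sum_{n\le i<n'}t_ig_k(i),
$$
where $\chi_k(N+1)=0$. If $n+b>N$ we take $n'=N+1$. Otherwise we average over $n\le n'<n+b$ with weights $d_{n'}$, so that the terms $\chi_k(n')$ telescope. In both cases
$$
|\chi_k(n)|\le\one_{n\le k<n+b}+\frac C{\ell(n)}\max\{|g_k(i)|:\ n-1\le i<n+b,\ i\le N\}.
$$
On this window $\rho(i,n)\le2$, so the second claim follows from \eqref{eq:rho} and \eqref{eq:g}.

Finally, $\dot\chi_k(n)=-\sum_i\dot t_i\,g_k(i)\chi_i(n)$ and $0\le\dot t_i\le2\Lambda\ell(i)^{-3}$. Thus
$$
|\dot\chi_k(n)|\le C\mu_k(u)\sum_i\frac1{\ell(i)}\Big(\frac{\ell(k)}{\ell(i)}\Big)^{3/2}e^{-5\rho(i,k)-4\rho(n,i)}\le C\mu_k(u)e^{-3\rho(n,k)}
$$
by \eqref{eq:rho} and the triangle inequality.
\end{proof}

We turn to $R_u$, which would vanish if $X$ were distributed as $N(0,D)$. Let $u\le n\le N$ and $\ell=\ell_u(n)$. For $h\in(\bR^m)^N$, extended by $h_i=0$ for $i>N$, define
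$$
\|h\|_{n,u}=|h_n|+\sup_{i\ge1,\,i\ne n}\frac{\ell\,|h_i-h_n|}{|i-n|(\sqrt\ell+|i-n|)}.
$$
This norm does not increase with $u$. We claim that
\begin{equation}\label{eq:noise}
E\|\zeta_u\|_{n,u}^2\le C/\ell_u(n).
\end{equation}
Indeed, $E|\zeta_n|^2=m\sum_{i\ge n}t_i\le C/\ell$. By Doob's inequality, $E\max_{|i-n|\le a}|\zeta_i-\zeta_n|^2$ is at most $Ca/\ell^2$ for $a\le\ell/2$, and at most $Ca$ in general. Summing over dyadic $a$, the supremum contributes at most $C\sum_{a\le\ell/2}(a\ell)^{-1}+C\sum_{a>\ell/2}\ell^2a^{-3}\le C/\ell$.

We also recall Fernique's inequality: every centered Gaussian vector $U$ in a normed space satisfies
\begin{equation}\label{eq:fernique}
E\exp\big(c\|U\|^2/E\|U\|^2\big)\le2.
\end{equation}

The next lemma is the only place where (A1)--(A3) are used.

\begin{lemma}\label{lem:cavity}
For $u\le n\le N$ there is an event $B_{n,u}$ with $P(B_{n,u})\le Ce^{-c\ell_u(n)}$ such that
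$$
|R_u(n)|\le C\hat E_u\Big[\frac1{n^2}+\frac1{\ell_u(n)}+\big(1+|X_n|+|\zeta_{u,n}|\big)\one_{B_{n,u}}+\|\zeta_u\|_{n,u}^2\Big].
$$
\end{lemma}

\begin{proof}
Write $\ell=\ell_u(n)$ and $\|\cdot\|=\|\cdot\|_{n,u}$. If $\ell<4$, take $B_{n,u}$ to be the whole space. Otherwise let $J\ge1$ be the largest integer with $2^J\le\sqrt\ell$. Put $\cO_0=\cA$, $\delta_0=1$ and $\cO_j=\cO_{n,j}$, and define
$$
M_j=E[X_n|\cO_j],\qquad C_j=\sum_i\Cov(X_n,X_i|\cO_j),\qquad \Psi_j=M_j+(C_j-\Sigma_n)\zeta_n.
$$
Then $\Psi_0=X_n-\Sigma_n\zeta_n$, so $|R(n)-\hat E\Psi_0|\le C\hat E[n^{-2}+|\zeta_n|^2]$. By (A2) and (A3),
$$
|\Psi_J|\le K4^{-J}(1+2^J|\zeta_n|)\le C(\ell^{-1}+|\zeta_n|^2).
$$
It remains to estimate $\hat E[\Psi_{j-1}-\Psi_j]$ for $1\le j\le J$.

\medskip
\noindent\textbf{The tilted law.} Fix $j$, let $r,\cO,\Delta,L$ be as in Assumption 1, and put $T=\sum_i\Delta_i$. As $r\le\sqrt\ell$, every $h$ satisfies
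\begin{equation}\label{eq:dual}
|\langle h,\Delta\rangle|\le\|h\|L,\qquad |\langle h,\Delta\rangle-h_n\cdot T|\le r\ell^{-1/2}\|h\|L.
\end{equation}
For a deterministic vector $x$ we have $Qx=E[\zeta\langle\zeta,x\rangle]$. Hence \eqref{eq:noise} and \eqref{eq:dual} give
\begin{equation}\label{eq:Q}
\|Q\Delta\|\le CL/\ell,\qquad 0\le\langle\Delta,Q\Delta\rangle\le CL^2/\ell.
\end{equation}
From now on let $h=Y-QE[X|\cO]=\zeta+Q\Delta$, which is $\cG_u\vee\cO$-measurable. Write $E''=E[\,\cdot\,|\cG_u\vee\cO]$. Let $E'$ be integration with respect to the original conditional law given $\cO$, with $h$ held fixed. By \eqref{eq:bayes},
$$
E''F=\frac{E'[Fe^H]}{E'[e^H]},\qquad H=\langle h,\Delta\rangle-\tfrac12\langle\Delta,Q\Delta\rangle.
$$
By (A1) and Jensen's inequality, the moments of $L/r$ under $E'$ are bounded. Since $E'\Delta=0$, we get $E'e^H\ge\exp(-Cr^2/\ell)\ge c$.

Consider the event $G_j=\{\|h\|\le1/(4K)\}$. On $G_j$ we have $H\le L/(4K)$, so $E''e^{L/(2K)}\le Ce^r$. Together with \eqref{eq:Q} this shows that, on $G_j$,
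\begin{equation}\label{eq:post}
E''L^2\le Cr^2,\qquad \|h\|^2\le2E''\|\zeta\|^2+C/\ell.
\end{equation}
Since $\|h\|\le\|\zeta\|+CL/\ell$, it follows from \eqref{eq:noise}, \eqref{eq:fernique} and (A1) that $P(G_j^c)\le Ce^{-c\ell}$. We take $B_{n,u}=\bigcup_{j\le J}G_j^c$.

\medskip
\noindent\textbf{Cancellation at first order.} Put $U=M_{j-1}-M_j$, $V=C_{j-1}-C_j$ and $\delta=\delta_{j-1}+\delta_j$. Then
$$
\Psi_{j-1}-\Psi_j=U+V\zeta_n=U+Vh_n-V(Q\Delta)_n.
$$
By (A2) and (A3), $|U|\le C\delta(1+L/r)$ and $|V|\le Cr\delta$. For $j=1$ this uses $U=\Delta_n$ and $C_0=0$. The law of total covariance gives
\begin{equation}\label{eq:cancel}
E'U=0,\qquad E'[UT^\top]+E'V=0.
\end{equation}
We work on $G_j$ and put $\kappa=r(\|h\|+\ell^{-1/2})$. By \eqref{eq:Q} and \eqref{eq:post}, $E''|V(Q\Delta)_n|\le C\delta r^2/\ell\le C\delta\kappa^2$. We claim that also
\begin{equation}\label{eq:step}
|E''[U+Vh_n]|\le C\delta\kappa^2.
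\end{equation}
If $\kappa\ge1$, this follows from \eqref{eq:post} and the bounds on $U$ and $V$. If $\kappa<1$, then Taylor's formula, \eqref{eq:dual} and \eqref{eq:Q} give
$$
|e^H-1-h_n\cdot T|\le C\kappa^2(1+L/r)^4e^{\|h\|L}.
$$
Moreover $E'e^{2\|h\|L}\le e^{2K\|h\|r}\le C$ by (A1) and Jensen's inequality. By the Cauchy--Schwarz inequality,
$$
E'[(U+Vh_n)e^H]=E'U+\big(E'[UT^\top]+E'V\big)h_n+E'[(h_n\cdot T)Vh_n]+O(\delta\kappa^2).
$$
The first two terms vanish by \eqref{eq:cancel}, and the third is $O(\delta\kappa^2)$. Dividing by $E'e^H\ge c$ proves \eqref{eq:step}.

Thus, by \eqref{eq:post}, on $G_j$ we have
$$
|E''[\Psi_{j-1}-\Psi_j]|\le C4^j(\delta_{j-1}+\delta_j)\big(\ell^{-1}+E''\|\zeta\|^2\big).
$$
On $G_j^c$ we use $|\Psi_{j-1}-\Psi_j|\le Cr\delta(1+|X_n|+|\zeta_n|)$. Applying $\hat E$ and summing over $j$ completes the proof, because $\sum_j4^j\delta_j\le K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:general}]
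Fix $k\le N$ and $p\ge1$. We apply \eqref{eq:identity} with $u_*=k-p$, so that $\ell_{u_*}(k)=1+p$. Note that the coupling itself does not depend on $k$ or $p$. Given $u$, let $J_a=\{n\ge u:2^a\le\ell_u(n)<2^{a+1}\}$ for $a\ge0$. These are intervals with at most $2^a$ elements. For $n<u<k$ we have $\rho_u(n,k)=u-n+\log\ell_u(k)$.

\medskip
\noindent\textbf{Bound on the terms at $u_*$.} By Lemma \ref{lem:green}, $\|G\|_p+\|G'\|_p\le Cp$. By the same lemma, \eqref{eq:rho} and (A4),
$$
\|\chi_{k,u_*}^\top X\|_p\le Cp\sum_{n<u_*}e^{-4(u_*-n)}+C\sum_{a\ge0}\min\Big\{\frac{2^a}p,\frac p{2^a}\Big\}^4(2^a+p)\le Cp.
$$

\medskip
Put $w_u(n)=\mu_k(u)e^{-3\rho_u(n,k)}$, and for $n<u$ let $B_{n,u}$ be the whole space. By Lemmas \ref{lem:green} and \ref{lem:cavity}, the integral in \eqref{eq:identity} is bounded by $C(\cE_1+\cE_2+\cE_3)$, where
\begin{align*}
\cE_1&=\int_{-\infty}^{u_*}\sum_{n\ge u}w_u(n)\big(n^{-2}+\ell_u(n)^{-1}\big)\,du,\\
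\cE_2&=\int_{-\infty}^{u_*}\sum_nw_u(n)\,\hat E_u\big[(1+|X_n|+|\zeta_{u,n}|)\one_{B_{n,u}}\big]\,du,\\
\cE_3&=\int_{-\infty}^{u_*}\sum_{n\ge u}w_u(n)\,\hat E_u\|\zeta_u\|_{n,u}^2\,du.
\end{align*}
All sums are restricted to $1\le n\le N$.

\medskip
\noindent\textbf{Bound on $\cE_1$.} By \eqref{eq:rho}, $\cE_1\le C\int_{-\infty}^{k-1}\mu_k(u)\,du\le C(1+\log k)$.

\medskip
\noindent\textbf{Bound on $\cE_2$.} Conditional expectation contracts $L^p$, so we may drop $\hat E_u$ for each fixed $u$. By (A4) and \eqref{eq:noise},
$$
\Big\|\sum_{n\in J_a}(1+|X_n|+|\zeta_{u,n}|)\Big\|_{2p}\le C(2^a+p),\qquad P\Big(\bigcup_{n\in J_a}B_{n,u}\Big)\le Ce^{-c2^a}.
$$
On $J_a$ we have $w_u(n)\le C2^{3a}\ell_u(k)^{-4}$. For $n<u$ we have $w_u(n)\le e^{-3(u-n)}\ell_u(k)^{-4}$ and $E|\zeta_{u,n}|^2\le C(1+u-n)$. By H\"older's inequality the $L^p$ norm of the integrand is at most
$$
C\ell_u(k)^{-4}\Big(p+\sum_{a\ge0}2^{3a}(2^a+p)e^{-c2^a/p}\Big)\le Cp^4\ell_u(k)^{-4}.
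$$
Integration over $u\le k-p$ gives $\|\cE_2\|_p\le Cp$.

\medskip
\noindent\textbf{Bound on $\cE_3$.} The triangle inequality would only give $p\log k$ here. We use the fact that different scales are driven by fresh noise. Let $u_j=k-2^j$ for $j\ge0$. For $u\in[u_{j+1},u_j)$ write
$$
\zeta_u=\sum_{a\ge0}\zeta_u^{(a)},\qquad \zeta_u^{(a)}=\zeta_{\min\{u,u_{j+a}\}}-\zeta_{u_{j+a+1}}.
$$
The vector $\zeta_u^{(a)}$ is independent of $\cG_{u_{j+a+1}}$. Let $n\ge u$ and $u'=\min\{u,u_{j+a}\}$. By Jensen's inequality, the monotonicity of the norms and \eqref{eq:noise},
$$
E\|\zeta_u^{(a)}\|_{n,u}^2\le E\|\zeta_{u'}\|_{n,u'}^2\le\frac C{\ell_{u'}(n)}\le C2^{-a}b_u(n),\qquad b_u(n):=\frac1{\ell_u(n)}+\frac1{\ell_u(k)}.
$$
In the last step we used that $\ell_{u'}(n)\ge2^{j+a-1}$ for $a\ge2$. By \eqref{eq:rho},
$$
\int_{u_{j+1}}^{u_j}\sum_nw_u(n)b_u(n)\,du\le Cm_j,\qquad m_j:=\min\{1,k2^{-j}\}^{1/2}.
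$$
Define the $\cG_{u_j}$-measurable variables
$$
A_{j,a}=\int_{u_{j+1}}^{u_j}\sum_{n\ge u}w_u(n)\,2^a\hat E_u\|\zeta_u^{(a)}\|_{n,u}^2\,du.
$$
By \eqref{eq:fernique} and Jensen's inequality, $E[\exp(cA_{j,a}/m_j)|\cG_{u_{j+a+1}}]\le2$. Since $m_j\le1$, it follows that
$$
E[\exp(cA_{j,a})|\cG_{u_{j+a+1}}]\le2^{m_j}.
$$
Fix a residue class modulo $a+1$ and condition successively, starting from the smallest $j$ in it. This gives $E\exp(c\sum_jA_{j,a})\le2^{\sum_jm_j}\le(2k)^C$, where $j$ runs over the class. Adding up the classes, we obtain
$$
\Big\|\sum_{j\ge0}A_{j,a}\Big\|_p\le C(a+1)(p+\log k).
$$
Finally, $\|\zeta_u\|_{n,u}^2\le C\sum_a2^{a/2}\|\zeta_u^{(a)}\|_{n,u}^2$ by the Cauchy--Schwarz inequality. Hence $\cE_3\le C\sum_a2^{-a/2}\sum_jA_{j,a}$, and $\|\cE_3\|_p\le C(p+\log k)$.

\medskip
\noindent\textbf{Conclusion.} Inserting these four bounds in \eqref{eq:identity} proves \eqref{eq:general}.
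\end{proof}

\section{Optimal rates for $\psi$-mixing sequences}\label{Sec3}

Let $(\omega_i)_{i\in\bZ}$ be random elements of arbitrary measurable spaces. Put $\cF_{a,b}=\sigma(\omega_i:a\le i\le b)$ and
$$
\psi(r)=\sup_k\sup\Big\{\Big|\frac{P(A\cap A')}{P(A)P(A')}-1\Big|:\ A\in\cF_{-\infty,k},\ A'\in\cF_{k+r,\infty},\ P(A)P(A')>0\Big\}.
$$
Let $X_1,X_2,\ldots$ be centered. We suppose that for all $n\ge1$ and $r\ge0$ there is an $\cF_{n-r,n+r}$-measurable $X_{n,r}$ with
$$
\|X_n-X_{n,r}\|_\infty\le\ve(r),
$$
where $\ve$ is finite and nonincreasing. If $(X_n)$ is itself $\psi$-mixing, one takes $\omega_n=X_n$ and $\ve=0$.

\begin{theorem}\label{thm:main}
Let the $X_n$ be real valued with $\sup_n\|X_n\|_\infty\le\gamma$ and $\sup_nV_n=\infty$. Suppose that
$$
\sum_{r\ge1}r\min\{1,\psi(r)\}<\infty,\qquad \sum_{r\ge1}r^3\ve(r)<\infty.
$$
Then there is a standard Brownian motion $B$ such that for all $x\ge0$,
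$$
P\Big(\sup_{n\ge1}\big(|S_n-B(V_n)|-C\log(2+V_n)\big)>x\Big)\le Ce^{-x/C}.
$$
The constant $C$ depends only on $\gamma$, $\psi$ and $\ve$. In particular, $S_n=B(V_n)+O(\log V_n)$ almost surely.
\end{theorem}

The proof shows that $V_n\le V_N+C$ for $n\le N$. We therefore get the following rate in the weak invariance principle.

\begin{corollary}\label{cor:W}
Under the assumptions of Theorem \ref{thm:main}, for all $p\ge1$ and all $N$ with $V_N\ge2$, the laws of $V_N^{-1/2}(S_n)_{n\le N}$ and $V_N^{-1/2}(B(V_n))_{n\le N}$ are at $\cW_p$-distance at most
$$
C\,\frac{p+\log V_N}{\sqrt{V_N}}.
$$
\end{corollary}

\begin{theorem}\label{thm:stat}
Let $(\omega_i)$ be stationary, and let $X_n=f((\omega_{n+i})_{i\in\bZ})$ take values in $\bR^m$. Suppose that $Ee^{\lambda|X_1|}<\infty$ for some $\lambda>0$, and that $\sum_{r\ge1}(r\psi(r)+r^2\ve(r))<\infty$. Put $\Sigma=\sum_{i\in\bZ}\Cov(X_0,X_i)$. Then there are a constant $C$ and a standard Brownian motion $B$ in $\bR^m$ such that for all $x\ge0$,
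$$
P\Big(\sup_{n\ge1}\big(|S_n-\Sigma^{1/2}B(n)|-C\log n\big)>x\Big)\le Ce^{-x/C}.
$$
\end{theorem}

\begin{remark}\label{rem:lower}
The logarithm cannot be removed for any bounded stationary example with $\Sigma=\sigma^2>0$. This is the classical argument on large increments. Let $a=\lfloor c\log N\rfloor$ with $c$ small. Each of the $\lfloor N/a\rfloor$ independent increments $\sigma(B(ia+a)-B(ia))$ exceeds $(\gamma+2)a$ with probability at least $N^{-1/2}$. So, under every coupling, $\max_{n\le N}|S_n-\sigma B(n)|\ge a$ with probability tending to one. Since $V_n=\sigma^2n+O(1)$, the distance in Corollary \ref{cor:W} is then of exact order $N^{-1/2}\log N$.
\end{remark}

\subsection{Verification of Assumption 1}

Choose $r_0$ with $\psi(r_0)\le1/2$. Put $\eta(r)=\min\{1,\psi(r)\}+\ve(r)$, with $\psi(0)=1$, and extend $\eta$ to real $r\ge0$ by taking integer parts. If $\sup_nE|X_n|^2<\infty$, then replacing the variables by their approximants gives
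\begin{equation}\label{eq:cov}
|\Cov(X_n,X_i)|\le C\eta(|i-n|/3).
\end{equation}
We also need a two-sided form of mixing. If $F$ is integrable and $\cF_{a,b}$-measurable, and $r\ge r_0$, then
\begin{equation}\label{eq:twosided}
\big|E[F|\cF_{-\infty,a-r}\vee\cF_{b+r,\infty}]-EF\big|\le7\psi(r)E|F|.
\end{equation}
Indeed, the joint law of the three blocks has a density between $(1-\psi(r))^2$ and $(1+\psi(r))^2$ with respect to the product of the marginals. For the two outer blocks the density is between $1-\psi(r)$ and $1+\psi(r)$. The conditional density is the ratio of the two.

\begin{lemma}\label{lem:verify}
Suppose that $\sum_r(r\min\{1,\psi(r)\}+r^2\ve(r))<\infty$. Put $X_i=0$ for $i\le0$, and suppose that for some $\lambda>0$ and all intervals $J$ with $|J|\ge r_0$,
\begin{equation}\label{eq:E}
E\Big[\exp\Big(\lambda\sum_{i\in J}|X_i|\Big)\,\Big|\,\omega_i,\ i\notin J\Big]\le e^{|J|}.
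\end{equation}
Then (A1)--(A4) hold with $\Sigma_n=\sum_{i\ge1}\Cov(X_n,X_i)$, with $\sum_j4^j\delta_j\le K$, and with $K$ depending only on $\psi,\ve,\lambda,m$.
\end{lemma}

\begin{proof}
Condition (A4) is immediate from \eqref{eq:E}. Put $s=8r_02^j$ and
$$
\cO=\cO_{n,j}=\sigma(\omega_i:|i-n|\ge s),\qquad \delta_j=C2^{-j}\sum_{l\ge s/16}\eta(l).
$$
Then $\sum_j4^j\delta_j\le C\sum_ll\eta(l)<\infty$, and $\eta(s/8)\le\delta_j$ if $C$ is large.

For $|i-n|\ge s$ we have $|\Delta_i|\le2\ve(|i-n|-s)$. By \eqref{eq:E}, $\sum_{|i-n|<s}E[|X_i|\,|\cO]\le Cs$. Hence $L\le C\sum_{|i-n|<s}|X_i|+Cs$, and (A1) follows from \eqref{eq:E} and Jensen's inequality.

Let $\cO'=\sigma(\omega_i:|i-n|\ge s/4)\supset\cO$. Applying \eqref{eq:twosided} to $X_{n,s/8}$ gives
\begin{equation}\label{eq:mean}
|E[X_n|\cO']|\le C\eta(s/8),
\end{equation}
which implies (A2).

We turn to (A3). Let $|i-n|\le s/2$. We apply \eqref{eq:twosided} to $X_{n,s/4}$, to $X_{i,s/4}$, to their norms and to their product. This gives $E[|X_i|\,|\cO]\le C$ and
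$$
|\Cov(X_n,X_i|\cO)-\Cov(X_n,X_i)|\le C\eta(s/4).
$$
If $|i-n|>s/2$, then $X_i$ is within $\ve(|i-n|-s/4)$ of an $\cO'$-measurable variable. By \eqref{eq:mean},
$$
|\Cov(X_n,X_i|\cO)|\le C\ve(|i-n|-s/4)+C\eta(s/8)E[|\Delta_i|\,|\cO].
$$
We sum these bounds over $i$, using $E[L|\cO]\le Cs$, and we bound $\sum_{|i-n|>s/2}|\Cov(X_n,X_i)|$ by \eqref{eq:cov}. The total is at most $C\sum_{l\ge s/16}\eta(l)$, which is (A3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stat}]
Here $\psi(1)<\infty$. Let $|J|\ge r_0$. The joint law of the past of $J$, the individual $\omega_i$ with $i\in J$, and the future of $J$ has density at most $(1+\psi(1))^{|J|+1}$ with respect to the product of the marginals. The joint density of the past and the future is at least $1/2$. Since $|X_i|\le|X_{i,0}|+\ve(0)$, we obtain \eqref{eq:E} after decreasing $\lambda$. By \eqref{eq:cov}, $|\Sigma_n-\Sigma|\le C/n$. If $\Sigma=I$, the theorem follows from Lemma \ref{lem:verify}, Proposition \ref{prop:general} with $d_n=1$, and Remark \ref{rem:tail}.

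In general we apply this to the normalized projection of $X_n$ onto the range of $\Sigma$. It remains to show that $a\cdot S_n$ is bounded when $\Sigma a=0$. Put $U_i=a\cdot X_i$ and
$$
H_n=\sum_{i\in\bZ}\big(E[U_i|\cF_{-\infty,n}]-U_i\one_{i\le n}\big).
$$
The $i$-th term is bounded by $C\eta(|i-n|/2)$, so $H_n$ is uniformly bounded. The variables $U_n+H_n-H_{n-1}$ are stationary martingale differences with variance $a^\top\Sigma a=0$. Hence $a\cdot S_n=H_0-H_n$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

As in \cite[Section 5]{HL}, we pass to blocks of bounded variance. Write $S_I=\sum_{n\in I}X_n$. By \eqref{eq:cov} there is $C_*$ such that, for every interval $I$,
\begin{equation}\label{eq:boundary}
\sum_{n\in I}\sum_{i\notin I}|\Cov(X_n,X_i)|\le C_*.
\end{equation}
In particular, $V_n\le V_N+2C_*$ for $n\le N$. Split the positive integers into consecutive intervals $I_1,I_2,\ldots$, each as short as possible subject to $\Var(S_{I_k})\ge C_*+1$. They are all finite, since $V_n$ is unbounded. Every subinterval $J$ of a block satisfies $\|S_J\|_2\le C$.

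Put $\tilde X_k=S_{I_k}$ and $d_k=\sum_l\Cov(\tilde X_k,\tilde X_l)$. By \eqref{eq:boundary},
\begin{equation}\label{eq:clock}
1\le d_k\le C,\qquad |V_n-v_k|\le C\quad\text{for }n\in I_k,
\end{equation}
where $v_k=d_1+\ldots+d_k$.

\medskip
\noindent\textbf{Exponential moments of a block.} Fix $I=I_k$ and let $M_n=E[S_I|\cF_{-\infty,n}]$ for $\min I-1\le n\le\max I$. The sum $S_{I\cap(-\infty,n]}$ is within $C$ of an $\cF_{-\infty,n}$-measurable variable. The sum $S_{I\cap(n,\infty)}$ is within $C$ of an $\cF_{n+r_0,\infty}$-measurable variable, so its conditional second moment given $\cF_{-\infty,n}$ is at most $C$. It follows that
$$
|M_n-S_{I\cap(-\infty,n]}|\le C,\qquad E[(S_I-M_{n-1})^2|\cF_{-\infty,n}]\le C.
$$
Thus $(M_n)$ has bounded BMO norm. The John--Nirenberg inequality for martingales \cite{Ga} states that the maximum of such a martingale has an exponential moment, with constants depending only on that norm. Hence
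\begin{equation}\label{eq:block}
E\exp\Big(c\max_{n\in I_k}|S_{I_k\cap(-\infty,n]}|\Big)\le2.
\end{equation}

\medskip
\noindent\textbf{The block process.} Let $\tilde\omega_k=(\omega_i)_{i\in I_k}$ for $k\ge1$, and $\tilde\omega_k=\omega_k$ for $k\le0$. Its mixing coefficients are at most $\psi(r)$. The variables $\tilde X_k$ have approximation coefficients $\tilde\ve(r)=2\sum_{l\ge r}\ve(l)$, and $\sum_rr^2\tilde\ve(r)<\infty$.

Each $\tilde X_k$ is within $C$ of a variable $\Theta_k$ which depends only on the $\omega_i$ with $i\in I_k$ at distance at least $r_0$ from the ends of $I_k$. By \eqref{eq:twosided}, the definition of $\psi(r_0)$ and \eqref{eq:block}, for every interval $J$,
$$
E\Big[\prod_{k\in J}e^{c|\Theta_k|}\,\Big|\,\tilde\omega_k,\ k\notin J\Big]\le5\,(3/2)^{|J|}\prod_{k\in J}Ee^{c|\Theta_k|}\le C^{|J|}.
$$
So \eqref{eq:E} holds for the block process with a small $\lambda$.

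By Lemma \ref{lem:verify} and \eqref{eq:clock}, Assumption 1 holds for $(\tilde X_k)$ with $\Sigma_k=d_k$. Let $B$ be given by Proposition \ref{prop:general}. Combining \eqref{eq:general}, \eqref{eq:clock}, \eqref{eq:block} and the Gaussian tail of $\sup_{|t-v_k|\le C}|B(t)-B(v_k)|$, we get
$$
\Big\|\max_{n\in I_k}|S_n-B(V_n)|\Big\|_p\le C(p+\log k).
$$
Since $k\le V_n+C$ for $n\in I_k$, the theorem follows from Remark \ref{rem:tail}. \qed

\section{Optimal rates for (nonstationary) dynamical systems}\label{Sec4}

\subsection{Application to uniformly hyperbolic maps}

Let $T$ be an Axiom A diffeomorphism restricted to a topologically mixing basic set, and let $\mu$ be the equilibrium state of a H\"older potential. A Markov partition represents $(T,\mu)$ by a Gibbs measure on a mixing subshift of finite type. The coordinate process has exponentially small $\psi(r)$, and H\"older observables have exponentially small $\ve(r)$, see \cite{Bo}. Theorem \ref{thm:stat} therefore gives the following result.

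\begin{corollary}
Let $f$ be an $\bR^m$-valued H\"older function with $\int f\,d\mu=0$. Then the conclusion of Theorem \ref{thm:stat} holds for $X_n=f\circ T^n$.
\end{corollary}

\subsection{Application to sequences of expanding maps}

Let $T_1,T_2,\ldots$ be maps of $[0,1]$, each with at most countably many $C^1$ branches, all of them onto. Assume that there are $\theta<1$ and $K>0$ such that every inverse branch $y$ satisfies $|y'|\le\theta$ and $\Lip(\log|y'|)\le K$. Let $x_1$ be uniformly distributed on $[0,1]$, and put $x_{n+1}=T_n(x_n)$.

\begin{corollary}
Let $f_n$ be real functions with uniformly bounded H\"older norms of a fixed exponent, and let $X_n=f_n(x_n)-Ef_n(x_n)$. If $V_n$ is unbounded, then the conclusions of Theorem \ref{thm:main} and Corollary \ref{cor:W} hold.
\end{corollary}

\begin{proof}
Let $\omega_n$ be the branch of $T_n$ that contains $x_n$. Then $\ve(r)$ is exponentially small. For $\psi(r)$ we use the standard coupling argument. Put $A=2K/(1-\theta)$ and $A'=\theta A+K<A$. Let $\mathcal C$ be the set of probability densities $\varphi$ with $\Lip(\log\varphi)\le A$.

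If $x_n$ has a density in $\mathcal C$, then the density $\varphi$ of $x_{n+1}$ satisfies $\Lip(\log\varphi)\le A'$, with or without conditioning on $\omega_n$. Such a density can be written as $\xi+(1-\xi)\varphi_1$, where $\varphi_1\in\mathcal C$ and $\xi=e^{-A'}(1-A'/A)$. Consequently, the density of $x_{n+r}$ given $\omega_1,\ldots,\omega_n$ differs from its unconditional density by at most $2e^A(1-\xi)^{r-1}$. The unconditional density is at least $e^{-A}$. Hence $\psi(r)\le2e^{2A}(1-\xi)^{r-1}$, and Theorem \ref{thm:main} applies.
\end{proof}

Since the constants do not depend on the sequence of maps, this is also a quenched result for random compositions with an arbitrary driving system.

\subsection{Application to Young towers with exponential tails}

Let $\pi$ be a probability measure on a countable set $\mathcal S$, and let $h:\mathcal S\to\mathbb N$ be integrable. The Bernoulli Young tower is the set of pairs $(s,l)$ with $s=(s_1,s_2,\ldots)\in\mathcal S^{\mathbb N}$ and $0\le l<h(s_1)$. The tower map $F$ sends $(s,l)$ to $(s,l+1)$ if $l+1<h(s_1)$, and to $((s_2,s_3,\ldots),0)$ otherwise. It preserves the probability measure proportional to $\pi^{\mathbb N}\times\text{counting}$. We consider bounded real observables $f$ such that, for some $\theta<1$,
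\begin{equation}\label{eq:lip}
|f(s,l)-f(s',l)|\le C\theta^k\quad\text{whenever }s_i=s_i'\text{ for }1\le i\le k.
\end{equation}

\begin{theorem}\label{thm:tower}
Suppose that $h$ has an exponential moment, and that $f$ has mean zero and satisfies \eqref{eq:lip}. Let $S_n=\sum_{i<n}f\circ F^i$. Then there are $\sigma\ge0$ and a standard Brownian motion $B$ such that
$$
S_n=\sigma B(n)+O(\log n)\quad\text{almost surely.}
$$
\end{theorem}

\begin{remark}
Korepanov \cite{Ko} proved that a nonuniformly expanding map whose return time has an exponential moment is a measure preserving factor of such a tower, and that H\"older observables lift to observables satisfying \eqref{eq:lip}. For the nonuniformly hyperbolic systems of Young \cite{Yo}, a H\"older observable reduces to the expanding case up to a bounded coboundary \cite{MN}. Theorem \ref{thm:tower} thus applies to H\"older observables of all systems modelled by Young towers with exponential tails. Examples are dispersing billiard maps with finite horizon and H\'enon maps at Benedicks--Carleson parameters.
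\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:tower}]
All error terms below are almost sure. Discarding the iterates before the first return to level $0$ changes $S_n$ by $O(1)$. So we may start at level $0$, with $s_i$ iid of law $\pi$.

\medskip
\noindent\textbf{Regrouping.} Let $\nu$ be the first $k\ge1$ with $\sum_{i\le k}h(s_i)\theta^{k-i}\le M$. If $\nu>k$, then $\sum_{i\le k}h(s_i)>(1-\theta)Mk$. So for large $M$, both $\nu$ and $\sum_{i\le\nu}h(s_i)$ have exponential moments. Repeating this stopping rule cuts $s$ into iid words $\omega_1,\omega_2,\ldots$.

Let $\tau_j$ be the total height of $\omega_j$, and let $R_j$ be the sum of $f$ over the corresponding $\tau_j$ iterates. Then $|R_j|\le C\tau_j$, and $ER_j=0$ by the ergodic theorem. By \eqref{eq:lip} and the choice of $\nu$, altering the words after $\omega_{j+r}$ changes $R_j$ by at most $CM\theta^r$.

Thus Theorem \ref{thm:stat} applies to $(\tau_j-\bar\tau,R_j)$, where $\bar\tau=E\tau_1$. We obtain independent standard Brownian motions $B_1,B_2$ and constants $a\ge0$, $b$, $b'$ with
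$$
\sum_{i\le j}\tau_i=\bar\tau j+aB_1(j)+O(\log j),\qquad \sum_{i\le j}R_i=bB_1(j)+b'B_2(j)+O(\log j).
$$
Let $j(n)$ be the number of words completed by time $n$. Since $\tau_j=O(\log j)$, we have $S_n=\sum_{i\le j(n)}R_i+O(\log n)$. If $a=0$, then $\tau_j$ is constant and the proof is complete.

\medskip
\noindent\textbf{Change of time.} For $a>0$ we use the Poisson construction of \cite{MR}. Put $\alpha=(\bar\tau/a)^2$ and $\beta=a^2/\bar\tau$. By the KMT theorem there is a rate one Poisson process $\Pi$, independent of $B_2$, whose arrival times satisfy $T_i=i+\sqrt\alpha B_1(i/\alpha)+O(\log i)$. Then
$$
\beta T_{\lfloor\alpha j\rfloor}=\sum_{i\le j}\tau_i+O(\log j),\qquad\text{so}\qquad \beta T_{\lfloor\alpha j(n)\rfloor}=n+O(\log n).
$$
Over intervals of length $O(\log n)$ in $[0,O(n)]$, the increments of Poisson processes and Brownian motions are $O(\log n)$. Hence $j(n)=P_n+O(\log n)$, where $P_n=\Pi(n/\beta)/\alpha$. Since $aB_1(j(n))=n-\bar\tau j(n)+O(\log n)$, we conclude that
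$$
S_n=\frac ba(n-\bar\tau P_n)+b'B_2(P_n)+O(\log n).
$$
The main term is a random walk whose increments are iid and centered and have an exponential moment. One more application of the KMT theorem finishes the proof.
\end{proof}

\end{document}
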